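\documentclass[10pt]{amsart}

\usepackage{amssymb}
\usepackage{amsthm}
\usepackage{amsmath}

\title[Transcendence and linear independence of almost all MLV's]{Transcendence and linear independence of almost all multiple $L$-values}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\Li}{\mathrm{Li}}
\newcommand{\T}{\mathbb{T}}

\begin{document}

\begin{abstract}
We prove that, in every weight $k\ge 2$, almost all multiple $L$-values of large level are transcendental, and that almost all tuples of them are linearly independent over the field of algebraic numbers. We also prove that the dilogarithm and the multiple logarithms take transcendental values at almost all rational points.
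\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}\label{sec1}

\noindent Fix a positive integer $r$, called the level, and write $\mu_r$ for the group of $r$-th roots of unity. An index set $(\mathbf{k};\mathbf{s})=(k_1,\ldots,k_n;s_1,\ldots,s_n)$ with $k_j\in\mathbb{Z}_{>0}$ and $s_j\in\mu_r$ has weight $k=k_1+\cdots+k_n$ and depth $n$. It is admissible if $(k_1,s_1)\neq(1,1)$. In that case its multiple $L$-value (MLV) of shuffle type \cite{AK} is
\begin{equation}\label{eqL}
L(\mathbf{k};\mathbf{s})=\lim_{m\to\infty}\sum_{m>m_1>\cdots>m_n>0}\frac{s_1^{m_1-m_2}\cdots s_{n-1}^{m_{n-1}-m_n}s_n^{m_n}}{m_1^{k_1}\cdots m_n^{k_n}}.
\end{equation}
For $k\ge2$ there are $r^2(r+1)^{k-2}$ admissible index sets of weight $k$. The same series with $|s_j|<1$ defines the multiple polylogarithms (MPL's). They include the multiple logarithms $L(1,\ldots,1;\mathbf{s})$ and the dilogarithm $\Li_2(x)=L(2;x)$.

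The basic problem about MLV's is to decide which linear relations they satisfy. Much is known about the existence of relations. P. Deligne and A. Goncharov \cite{DG} bounded the dimension of the span from above, and explicit families were given by T. Arakawa and M. Kaneko \cite{AK} and by G. Kawashima and T. Tanaka \cite{KT}. Less is known about the absence of relations. Approximation methods give irrationality, or linear independence over a fixed number field, for values of MPL's at suitably small arguments \cite{H,RV,DHK,K}, for particular $L$-values \cite{CDT}, and for many odd zeta values \cite{F}. These results do not give transcendence. The MLV's that are known to be transcendental are essentially those with a closed form, such as a rational multiple of a power of $\pi$ or of a logarithm, for the value or for its real or imaginary part. We know of no rational $x\in(0,1)$ for which $\Li_2(x)$ has been proved transcendental.

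Here we show that typical MLV's satisfy no linear relation over $\Qb$. Throughout the paper, $\Lambda$ denotes a $\Qb$-vector subspace of $\mathbb{C}$ of dimension at most $D$, where $D\ge1$. The main result, Theorem \ref{thmMain}, says that for each $k\ge2$ there is $\kappa>0$ such that
$$ \frac{\#\{(\mathbf{k};\mathbf{s})\ \text{admissible of weight $k$ and level $r$}\mid L(\mathbf{k};\mathbf{s})\in\Lambda\}}{r^2(r+1)^{k-2}}\ll_{k,\varepsilon}\Bigl(\frac{D}{r^{1-\varepsilon}}\Bigr)^{\kappa} $$
for every $\varepsilon>0$, uniformly in $r$ and $\Lambda$. Thus, as $r\to\infty$, almost all MLV's of weight $k$ are transcendental. Moreover, a small power of $r$ of them, chosen at random, are linearly independent over $\Qb$ with probability tending to $1$.

The proof rests on functional equations, which are derived in $\S\ref{sec2}$. After we take finite differences in its arguments, the real or the imaginary part of an MPL on the unit circle becomes a kernel of bounded rank in two of the variables, and a logarithm lies in the span of its rows. The part in question is the one that occurs in the parity theorem of E. Panzer \cite{P}, although we do not use that theorem.

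In $\S\ref{sec3}$, we observe that any dense set of index sets contains many of the configurations on which this kernel is evaluated, and we apply Baker's theorem. Functional equations have been combined with Baker's theorem before, to prove transcendence with few exceptions for the digamma function \cite{MS} and for $\log\Gamma(x)+\log\Gamma(1-x)$ \cite{GMR}. The counting arguments are those of \cite{KST,E}.

Rational arguments are treated in $\S\ref{sec4}$. We prove that the multiple logarithms of every weight are transcendental at almost all rational points (Theorem \ref{thmLog}), and that $\Li_2(x)$ is transcendental for almost all rational numbers $x<1$, ordered by height (Theorem \ref{thmDilog}).

Four lemmata of a technical nature are proved in $\S\ref{sec5}$. Our theorems are statements of density one. They do not decide the nature of any prescribed value, and they do not determine the dimension of the space of MLV's.

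\section{MPL}\label{sec2}

\noindent This section contains the analytic part of the argument. We recall the integral representation of MPL's and deduce two functional equations from the composition of paths.

\subsection{Iterated Integrals}\label{subsec2-1}

\noindent Put $\omega_a=du/(u-a)$ for $a\in\mathbb{C}$, and $\omega_\infty=0$. In an iterated integral $\int_p^q\xi_1\cdots\xi_l$, the form $\xi_1$ is the one nearest to the initial point $p$, and the empty integral is $1$. If the path passes through a point $o$, then K.-T. Chen's formula \cite{C} reads
\begin{equation}\label{eqChen}
\int_p^q\xi_1\cdots\xi_l=\sum_{j=0}^l\int_p^o\xi_1\cdots\xi_j\int_o^q\xi_{j+1}\cdots\xi_l .
\end{equation}
It holds for any $p,o,q$ in an arc, or in a simply connected domain, on which the forms are holomorphic. Termwise integration and Abel's theorem give the usual representation
\begin{equation}\label{eqInt}
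L(\mathbf{k};b/a_1,\ldots,b/a_n)=(-1)^n\int_0^b\omega_{a_n}\omega_0^{k_n-1}\cdots\omega_{a_1}\omega_0^{k_1-1}
\end{equation}
for $0<|b|\le|a_j|$ and $b\ne a_j$, where the path is a segment.

The next lemma is proved in $\S\ref{sec5}$.

\begin{lem}\label{lemZ1}
For each $l\ge1$ there is an integer $h$ with the following property. For any positive real numbers $e_1,\ldots,e_l$, every non-trivial $\mathbb{C}$-linear combination of the functions
$$ p\longmapsto\int_p^0\omega_{e_1}\cdots\omega_{e_j}\qquad(0\le j\le l) $$
has fewer than $h$ zeros in the interval $p<\min_je_j$.
\end{lem}

\subsection{A Functional Equation on the Unit Circle}\label{subsec2-2}

\noindent Let $\T$ be the unit circle. In this subsection we fix $\mathbf{k}$ of weight $k$, with $k_1=1$ and depth $n\ge2$. For $\mathbf{s}\in(\T\setminus\{1\})^n$, put
$$ P(\mathbf{k};\mathbf{s})=\mathrm{Im}\bigl(i^{\,n-k}L(\mathbf{k};\mathbf{s})\bigr). $$
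Take points $a_j,a_j'\in\T$ $(1\le j\le n)$ with $a_j\ne a_j'$ for $j<n$. Set
$$ \theta=\omega_0/i,\qquad\eta_j=\omega_{a_j}-\omega_{a_j'},\qquad l=k-1, $$
and define forms $\xi_1,\ldots,\xi_l$ by the equality of words
$$ \eta_n\,\xi_1\cdots\xi_l=\eta_n\theta^{k_n-1}\cdots\eta_2\theta^{k_2-1}\eta_1 . $$
In particular $\xi_l=\eta_1$, and no $\xi_j$ depends on $a_n$. We regard $a=a_n$ as a variable and keep the other $2n-1$ points fixed. For $b\in\T$ different from all $2n$ points, let
$$ \Delta(a,b)=\mathrm{Im}\int_0^b\eta_n\,\xi_1\cdots\xi_l . $$
By (\ref{eqInt}) and multilinearity,
\begin{equation}\label{eqBox}
\Delta(a,b)=\sum_{\alpha_j\in\{a_j,a_j'\}}\pm P(\mathbf{k};b/\alpha_1,\ldots,b/\alpha_n),
\end{equation}
a sum of $2^n$ terms.

For $o\in\T$, let $R_o$ be the ray from $0$ to $\infty$ through $o$. If $o$ is not one of the $2n-1$ fixed points, we define, for $0\le j\le l$ and $a\notin R_o$,
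$$ T_j(u)=\int_u^o\xi_1\cdots\xi_j,\qquad C_j(a)=\int_{R_o}\Bigl(\frac1{u-a}-\frac1{u-a_n'}\Bigr)T_j(u)\,du, $$
where the first integral is taken along $R_o$.

\begin{prop}\label{propFE}
Let $J\subset\T$ be an open arc containing none of the $2n$ points $a_j,a_j'$, and let $o,b\in J$. Then
$$ 2i\,\Delta(a,b)=\sum_{j=0}^lC_j(a)S_j(b),\qquad S_j(b)=\int_o^b\xi_{j+1}\cdots\xi_l, $$
where the last integral is taken along $J$. Moreover,
$$ S_{l-1}(b)=\lambda(b)-\lambda(o),\qquad\lambda(b)=\log\Bigl|\frac{b-a_1}{b-a_1'}\Bigr| . $$
\end{prop}

\begin{proof}
Let $\iota(u)=1/\bar u$. For $e\in\T$ we have $\iota^*\omega_e=\overline{\omega_e-\omega_0}$, and $\iota^*\omega_0=-\overline{\omega_0}$. Hence $\iota^*\eta_j=\overline{\eta_j}$ and $\iota^*\theta=\overline{\theta}$. The map $\iota$ carries the segment from $0$ to $b$ to the part of $R_b$ running from $\infty$ to $b$. Therefore
$$ 2i\,\Delta(a,b)=\int_0^b\eta_n\xi_1\cdots\xi_l-\int_\infty^b\eta_n\xi_1\cdots\xi_l=\int_{R_b}\eta_n(u)\int_u^b\xi_1\cdots\xi_l . $$
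All the forms are holomorphic in the open sector spanned by $J$. In the closed subsector between $R_b$ and $R_o$, the inner integral is $O(1+|\log|u||^l)$ and $\eta_n=O(|du|/(1+|u|^2))$. So the integral converges, and by Cauchy's theorem we may replace $R_b$ with $R_o$. Expanding the inner integral by (\ref{eqChen}) gives the first formula.

Since $\iota$ fixes $\T$ pointwise, $\eta_1$ is real along $J$. Thus $S_{l-1}(b)=\int_o^b\eta_1$ equals its real part, which is $\lambda(b)-\lambda(o)$.
\end{proof}

To solve this equation for $S_{l-1}$, we need the functions $C_j$ to be independent in a uniform way. The following lemma is also proved in $\S\ref{sec5}$.

\begin{lem}\label{lemZ2}
There is an integer $h$, depending only on $k$, such that every non-trivial $\mathbb{C}$-linear combination of $C_0,\ldots,C_l$ has fewer than $h$ zeros in $\T\setminus\{o\}$.
\end{lem}

\subsection{A Functional Equation for the Dilogarithm}\label{subsec2-3}

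\noindent For real $x<1$, we have $\Li_2(x)=-\int_0^x\omega_1\omega_0$. For distinct $a,b,c,d\in\mathbb{P}^1(\mathbb{R})$, let $[a,b,c,d]$ be the image of $d$ under the M\"obius transformation sending $a,b,c$ to $0,1,\infty$. The next identity is a form of the classical five-term relation, and we include a direct proof.

\begin{prop}\label{prop16}
Let $a_0\ne a_1$, $b_0\ne b_1$, $c_0\ne c_1$ and $d_0,d_1$ be points of $\mathbb{P}^1(\mathbb{R})$. Suppose that each of the sixteen quadruples $(a_i,b_j,c_m,d_t)$ has distinct entries and cross-ratio less than $1$. Let $f$ and $g$ be real M\"obius transformations with divisors $(b_0)-(b_1)$ and $(c_0)-(c_1)$. Then
$$ \sum_{i,j,m,t\in\{0,1\}}(-1)^{i+j+m+t}\,\Li_2([a_i,b_j,c_m,d_t])=\log\Bigl|\frac{f(a_1)}{f(a_0)}\Bigr|\cdot\log\Bigl|\frac{g(d_0)}{g(d_1)}\Bigr|, $$
and the first factor on the right is not zero.
\end{prop}

\begin{proof}
The condition $[a,b,c,d]<1$ means that one of the two arcs from $a$ to $d$ contains neither $b$ nor $c$. Along this arc, a change of variable gives
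$$ \Li_2([a,b,c,d])=-\int_a^d(\omega_b-\omega_c)(\omega_a-\omega_c). $$
For fixed $i$ and $t$, the arc is the same for all $j$ and $m$. The alternating sum over $j$ and $m$ is therefore $\int_{a_i}^{d_t}\beta\gamma$, where $\beta=d\log f$ and $\gamma=d\log g$.

The union of the four arcs is a closed arc which avoids $b_0,b_1,c_0,c_1$. Apply (\ref{eqChen}) with $o$ in this arc. The terms depending on only one of $i$ and $t$ cancel, and $\int_{a_0}^{a_1}\beta\cdot\int_{d_1}^{d_0}\gamma$ remains. This is the right-hand side. Finally, $f$ is injective and has constant sign on the arc, so $|f(a_0)|\ne|f(a_1)|$.
\end{proof}

\section{Roots of Unity}\label{sec3}

\noindent We now prove the main theorem. The density of a subset $E$ of a finite set $X$ is $\#E/\#X$, and dimensions are taken over $\Qb$ unless we say otherwise.

\subsection{Basic Tools}\label{subsec3-1}

\noindent The only result of transcendence theory that we use is the following.

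\begin{thm}[A. Baker {\cite[Theorem 2.1]{B}}]\label{thmB}
Logarithms of non-zero algebraic numbers which are linearly independent over $\mathbb{Q}$ are linearly independent over $\Qb$.
\end{thm}

We also need two standard facts from extremal combinatorics (see \cite{E,KST}).

\begin{lem}\label{lemC}
Let $X,X_1,\ldots,X_n$ and $Z$ be non-empty finite sets.
\begin{itemize}
\item[(i)] Let $E\subset X_1\times\cdots\times X_n\times Z$ have density $\delta$. Then the set of $(x_1,x_1',\ldots,x_n,x_n',z)$ such that
$$ \{x_1,x_1'\}\times\cdots\times\{x_n,x_n'\}\times\{z\}\subset E $$
has density at least $\delta^{2^n}$.
\item[(ii)] Let $E\subset X\times Z$. Suppose that $\mathcal{A}\times\mathcal{B}\subset E$ and $\#\mathcal{A}=h$ imply $\#\mathcal{B}\le t$. Then the density of $E$ is at most $h/\#X+(t/\#Z)^{1/h}$.
\end{itemize}
\end{lem}

\begin{proof}
(i) By the Cauchy--Schwarz inequality, doubling one coordinate turns a set of density $\delta$ into a set of density at least $\delta^2$. We do this $n$ times.

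(ii) Let $d_z$ be the number of $x$ with $(x,z)\in E$. Double counting gives $\sum_z\binom{d_z}{h}\le t\binom{\#X}{h}$. Hence $\sum_z\max(d_z-h,0)^h\le t(\#X)^h$, and H\"older's inequality gives the bound.
\end{proof}

For $x\in\mu_r$, put $\ell(x)=\log|1-x|$ if $x\ne1$, and $\ell(1)=0$. These numbers satisfy many relations when $r$ is composite. The next lemma, proved in $\S\ref{sec5}$, says that the relations cost at most a factor $r^\varepsilon$.

\begin{lem}\label{lemCyc}
Let $\varepsilon>0$. For every $r$ there is a set $\mathcal{X}_r\subset\mu_r^2$ with $\#\mathcal{X}_r\ll_\varepsilon r^{1+\varepsilon}$ and the following property. Let $(x_1,y_1),\ldots,(x_t,y_t)\in\mu_r^2\setminus\mathcal{X}_r$, where the $x_j$ are distinct and the $y_j$ are distinct. If the numbers $\ell(x_j)-\ell(y_j)$ span a space of dimension $\rho$, then $t\ll_\varepsilon\rho\,r^\varepsilon$.
\end{lem}

\subsection{Recovering the Logarithms}\label{subsec3-2}

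\noindent We keep the notation of $\S\ref{subsec2-2}$, and let $h$ be the integer of Lemma \ref{lemZ2}.

\begin{prop}\label{propKey}
Let $\mathcal{A},\mathcal{B}\subset\T$ with $\#\mathcal{A}=h$. Suppose that $\mathcal{B}$ is disjoint from $\mathcal{A}$ and from the $2n-1$ fixed points, and that $\Delta(a,b)\in\Lambda$ for all $(a,b)\in\mathcal{A}\times\mathcal{B}$. Then the numbers $\lambda(b)$ $(b\in\mathcal{B})$ span a space of dimension at most $(h+2n)(kD+1)$.
\end{prop}

\begin{proof}
The set $\mathcal{A}$ and the fixed points cut $\T$ into fewer than $h+2n$ open arcs. Let $J$ be one of them, and choose $o\in J$. By Lemma \ref{lemZ2}, the matrix $(C_j(a))_{a\in\mathcal{A},\,0\le j\le l}$ has rank $l+1=k$. So there are a subset $\mathcal{A}_0\subset\mathcal{A}$ with $k$ elements and complex numbers $e_a$ $(a\in\mathcal{A}_0)$ such that
$$ \sum_{a\in\mathcal{A}_0}e_aC_j(a)=\begin{cases}1&j=l-1,\\0&j\ne l-1.\end{cases} $$
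For $b\in\mathcal{B}\cap J$, Proposition \ref{propFE} now gives
$$ \lambda(b)=\lambda(o)+2i\sum_{a\in\mathcal{A}_0}e_a\Delta(a,b)\ \in\ \Qb\,\lambda(o)+\sum_{a\in\mathcal{A}_0}e_a\Lambda . $$
The space on the right does not depend on $b$ and has dimension at most $kD+1$. Summing over the arcs gives the bound.
\end{proof}

\subsection{Linear Independence of MLV's}\label{subsec3-3}

\noindent Put $\kappa=1/(2^kh)$. We first treat one $\mathbf{k}$ at a time, and prove the result for the real numbers $P(\mathbf{k};\mathbf{s})$.

\begin{thm}\label{thmP}
Let $\mathbf{k}$ have weight $k$, depth $n\ge2$ and $k_1=1$. For every $\varepsilon>0$, we have
$$ \#\{\mathbf{s}\in(\mu_r\setminus\{1\})^n\mid P(\mathbf{k};\mathbf{s})\in\Lambda\}\ll_{k,\varepsilon}r^n\Bigl(\frac{D}{r^{1-\varepsilon}}\Bigr)^{\kappa}. $$
\end{thm}

\begin{proof}
We may assume $D\le r^{1-\varepsilon}$. Write the left-hand side as $\delta r^n$. The set
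$$ E=\{(a_1,\ldots,a_n,b)\in\mu_r^{n+1}\mid b\ne a_j\text{ for all }j,\ P(\mathbf{k};b/a_1,\ldots,b/a_n)\in\Lambda\} $$
has density $\delta$. Let $E'\subset\mu_r^{2n+1}$ consist of the tuples $(a_1,a_1',\ldots,a_n,a_n',b)$ such that
\begin{itemize}
\item[(a)] $\{a_1,a_1'\}\times\cdots\times\{a_n,a_n'\}\times\{b\}\subset E$,
\item[(b)] $a_j\ne a_j'$ for $j<n$, and $(b/a_1,b/a_1')\notin\mathcal{X}_r$.
\end{itemize}
By Lemmata \ref{lemC} (i) and \ref{lemCyc}, the density of $E'$ is at least $\delta^{2^n}-O(r^{\varepsilon-1})$.

Fix all coordinates except $a=a_n$ and $b$, and consider the corresponding fiber of $E'$ in $\mu_r^2$. Suppose that it contains $\mathcal{A}\times\mathcal{B}$, where $\#\mathcal{A}=h$ and $\mathcal{B}$ is not empty. By (a) and (\ref{eqBox}), we have $\Delta(a,b)\in\Lambda$ on $\mathcal{A}\times\mathcal{B}$. By Proposition \ref{propKey}, the numbers
$$ \lambda(b)=\ell(b/a_1)-\ell(b/a_1')\qquad(b\in\mathcal{B}) $$
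span a space of dimension $O(D)$. Then (b) and Lemma \ref{lemCyc} give $\#\mathcal{B}\ll Dr^\varepsilon$.

By Lemma \ref{lemC} (ii), every fiber has density $O((Dr^{\varepsilon-1})^{1/h})$, and so does $E'$. Comparing the two estimates, we get $\delta^{2^n}\ll(Dr^{\varepsilon-1})^{1/h}$. The theorem follows because $n\le k$.
\end{proof}

\begin{thm}\label{thmMain}
Let $k\ge2$ and $\varepsilon>0$. Among the admissible index sets of weight $k$ and level $r$, those with $L(\mathbf{k};\mathbf{s})\in\Lambda$ have density
$$ O_{k,\varepsilon}\Bigl(\bigl(D/r^{1-\varepsilon}\bigr)^{\kappa}\Bigr). $$
\end{thm}

\begin{proof}
The index sets with $k_1\ge2$, or with some $s_j=1$, have density $O_k(1/r)$. The others have depth at least $2$. For them, $L(\mathbf{k};\mathbf{s})\in\Lambda$ implies that $P(\mathbf{k};\mathbf{s})$ lies in the sum of $\Lambda$ and its complex conjugate. This sum is a $\Qb$-vector space of dimension at most $2D$, so Theorem \ref{thmP} applies to each of the finitely many $\mathbf{k}$.
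\end{proof}

\begin{cor}\label{corMain}
Fix $k\ge2$, and consider the admissible index sets of weight $k$ and level $r$ as $r\to\infty$.
\begin{itemize}
\item[(i)] The MLV is transcendental outside a set of density $O(r^{-\kappa/2})$.
\item[(ii)] For fixed $\delta,\varepsilon>0$, the MLV's of any family of index sets of density at least $\delta$ span a $\Qb$-vector space of dimension $\gg r^{1-\varepsilon}$.
\item[(iii)] Choose $N\le r^{\kappa/8}$ index sets independently and uniformly at random. With probability $1-O(r^{-\kappa/4})$, their MLV's and $1$ are linearly independent over $\Qb$.
\end{itemize}
\end{cor}

\begin{proof}
For (i), take $\Lambda=\Qb$ and $\varepsilon=1/2$. For (ii), take for $\Lambda$ the span in question. For (iii), each value lies in the span of $1$ and the preceding values with probability $O((N/r^{1/2})^\kappa)$, and $N^{1+\kappa}r^{-\kappa/2}\le r^{-\kappa/4}$.
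\end{proof}

\begin{rmk}
These results hold for all four types of MLV's considered in \cite{KT}. The harmonic type is obtained from the shuffle type by the bijection $\mathbf{s}\mapsto(s_1,s_1s_2,\ldots,s_1\cdots s_n)$. For the non-strict values, $\omega_{a_j}$ is replaced by $\omega_{a_j}-\omega_0$ for $j<n$ in (\ref{eqInt}). This does not change the differences $\eta_j$, so (\ref{eqBox}) remains valid.
\end{rmk}

\begin{rmk}
The condition $k_1=1$ is what makes $S_{l-1}$ a cyclotomic logarithm. We prove nothing for a fixed $\mathbf{k}$ with $k_1\ge2$, nor for the complementary part $\mathrm{Re}(i^{\,n-k}L(\mathbf{k};\mathbf{s}))$, nor for a fixed level such as $r=1$.
\end{rmk}

\section{Rational Points}\label{sec4}

\noindent At real arguments, complex conjugation gives no information. We obtain a kernel of bounded rank by moving both endpoints of the integral instead. The height of a point $A/C\in\mathbb{P}^1(\mathbb{Q})$ in lowest terms is $\max(|A|,|C|)$. We write $\mathcal{F}_M$ for the set of points of height at most $M$, so that $\#\mathcal{F}_M\asymp M^2$.

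\subsection{Multiple Logarithms}\label{subsec4-1}

\noindent The following lemma takes the place of Lemma \ref{lemCyc}.

\begin{lem}\label{lemRank}
At most $(1+4\log_2X)^D$ positive rational numbers $y$ of height at most $X$ satisfy $\log y\in\Lambda$.
\end{lem}

\begin{proof}
By Theorem \ref{thmB}, these numbers generate a group of rank at most $D$. So their vectors of valuations $(v_p(y))_p$ span a real space of dimension at most $D$. In the norm $\sum_p|v_p|\log_2p$, the vectors have length at most $2\log_2X$ and mutual distances at least $1$. Comparing the volumes of balls gives the bound.
\end{proof}

\begin{thm}\label{thmLog}
For each $k\ge1$ there is $\kappa'>0$ such that the number of integer tuples $(q,a_1,\ldots,a_k)$ with $0<q<a_j\le H$ and
$$ L(1,\ldots,1;q/a_1,\ldots,q/a_k)\in\Lambda $$
is $O_{k,D}(H^{k+1-\kappa'})$. In particular, this value is transcendental for almost all such tuples.
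\end{thm}

\begin{proof}
Let $N$ be the number in question. By (\ref{eqInt}), the value is $\pm\int_0^q\omega_{a_k}\cdots\omega_{a_1}$. Translating all the points by $p\in\{1,\ldots,H\}$, we obtain $NH$ distinct tuples $(p,q,a_1,\ldots,a_k)$ with $1\le p<q<a_j\le2H$ and
$$ \int_p^q\omega_{a_k}\cdots\omega_{a_1}=\sum_{j=0}^k\int_p^0\omega_{a_k}\cdots\omega_{a_{j+1}}\int_0^q\omega_{a_j}\cdots\omega_{a_1}\ \in\ \Lambda . $$
Fix $a_1,\ldots,a_k$. Suppose that this holds for all $(p,q)\in\mathcal{A}\times\mathcal{B}$, where $\#\mathcal{A}$ is the integer $h$ of Lemma \ref{lemZ1} for $l=k$. By that lemma, the matrix formed by the first factors, indexed by $p\in\mathcal{A}$ and $j$, has rank $k+1$. As in the proof of Proposition \ref{propKey}, we can solve for the second factor with $j=1$, which is $\log(1-q/a_1)$. So these logarithms, for $q\in\mathcal{B}$, lie in a space of dimension at most $(k+1)D$.

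Lemma \ref{lemRank} gives $\#\mathcal{B}\ll H^{1/2}$. By Lemma \ref{lemC} (ii), there are $O(H^{2-1/(2h)})$ pairs $(p,q)$. Summing over the $a_j$ proves the theorem with $\kappa'=1/(2h)$.
\end{proof}

\subsection{The Dilogarithm at Cross-ratios}\label{subsec4-2}

\noindent The dilogarithm has only one argument. We gain room by writing that argument as a cross-ratio.

\begin{prop}\label{propCR}
Let $M\ge1$, and let $V$ be large enough in terms of $M$ and $D$. The number of quadruples of distinct points $(a,b,c,d)\in\mathcal{F}_M^3\times\mathcal{F}_V$ with
$$ [a,b,c,d]<1,\qquad\Li_2([a,b,c,d])\in\Lambda $$
is $O(M^{23/4}V^2)$, with an absolute implied constant.
\end{prop}

\begin{proof}
Let $E$ be the set of these quadruples and $\delta$ its density. Fix $a_0\ne a_1$, $b_0\ne b_1$ and $c_0\ne c_1$ in $\mathcal{F}_M$. Let $\mathcal{B}$ be the set of $d$ such that all eight quadruples $(a_i,b_j,c_m,d)$ belong to $E$. Suppose that it has an element $d_1$.

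Choose $f$ and $g$ as in Proposition \ref{prop16}, with rational coefficients. By that proposition, the number $\varrho=\log|f(a_1)/f(a_0)|$ is not zero, and
$$ \log|g(d)/g(d_1)|\in\varrho^{-1}\Lambda\qquad(d\in\mathcal{B}). $$
The rational number $|g(d)/g(d_1)|$ has height $O_M(V^2)$, and each of its values comes from at most two points $d$. Lemma \ref{lemRank} gives $\#\mathcal{B}\ll_{M,D}(\log V)^D$.

The sextuples with $a_0=a_1$, $b_0=b_1$ or $c_0=c_1$ have density at most $3/\#\mathcal{F}_M$. Hence Lemma \ref{lemC} (i) yields
$$ \delta^8\le\frac3{\#\mathcal{F}_M}+O_{M,D}\Bigl(\frac{(\log V)^D}{V^2}\Bigr). $$
For large $V$ we get $\delta\ll M^{-1/4}$, as required.
\end{proof}

\subsection{Transcendence of the Dilogarithm}\label{subsec4-3}

\noindent It remains to write almost every rational number as a cross-ratio, so economically that the saving $M^{-1/4}$ survives. Put $\tau=1/200$. For large $Y$ and $j=1,2,3$, let $I_j$ be the set of primes in $[Y^{1+(j-1)\tau/3},Y^{1+j\tau/3})$. Let $\mathcal{S}_Y$ be the set of $(A,C)\in\mathbb{Z}^2$ for which there are $p_j\in I_j$ with
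$$ p_1\mid A,\qquad p_2\mid C-A,\qquad p_3\mid C. $$
The proof of the next lemma is postponed to $\S\ref{sec5}$.

\begin{lem}\label{lemLat}
Put $M=4Y^{1/2+3\tau}$ and $V=6HY^{-3/2+2\tau}$, where $H$ is large enough in terms of $Y$. Consider the pairs $(A,C)\in\mathcal{S}_Y$ with $|A|\le H$, $0<C\le H$ and $A\ne0,C$. With $O(H^2Y^{-2\tau})$ exceptions, $A/C$ is the cross-ratio of a quadruple in $\mathcal{F}_M^3\times\mathcal{F}_V$. The implied constant is absolute.
\end{lem}

\begin{thm}\label{thmDilog}
The number of rational $x<1$ of height at most $H$ with $\Li_2(x)\in\Lambda$ is $o(H^2)$ as $H\to\infty$. In particular, $\Li_2(x)$ is transcendental for almost all rational $x<1$. Its values on any set of such $x$ of positive upper density span an infinite-dimensional $\Qb$-vector space.
\end{thm}

\begin{proof}
Let $N(H)$ be this number, and write $x=A/C$ in lowest terms with $C>0$. For fixed $Y$ and large $H$, Proposition \ref{propCR} and Lemma \ref{lemLat} show that the pairs $(A,C)\in\mathcal{S}_Y$ contribute
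$$ \ll M^{23/4}V^2+H^2Y^{-2\tau}\ll H^2\bigl(Y^{-1/8+85\tau/4}+Y^{-2\tau}\bigr)\ll H^2Y^{-1/100}. $$

The set $\mathcal{S}_Y$ is periodic, and its density in $\mathbb{Z}^2$ is
$$ \prod_{j=1}^3\Bigl(1-\prod_{p\in I_j}\Bigl(1-\frac1p\Bigr)\Bigr). $$
By Mertens' theorem, this is at least an absolute constant $\nu>0$ for large $Y$. Now take $Y_m=Y^{2^m}$ for $0\le m<m_0$. The sets $\mathcal{S}_{Y_m}$ are defined by congruences modulo disjoint sets of primes. By the Chinese remainder theorem, the complement of their union has density at most $(1-\nu)^{m_0}$. Therefore
$$ \limsup_{H\to\infty}\frac{N(H)}{H^2}\ll(1-\nu)^{m_0}+\sum_{m\ge0}Y_m^{-1/100}. $$
Letting $m_0$ and $Y$ tend to infinity completes the proof.
\end{proof}

\section{Proofs of Lemmata}\label{sec5}

\noindent The first two proofs use the following known facts. Let $F(x,y)$ be a real semialgebraic function which is integrable in $y$ for every $x$. By \cite{CLR} (see also \cite{CM}), the function $\int F(x,y)\,dy$ is a polynomial in globally subanalytic functions of $x$ and their logarithms. It is therefore definable in the structure $\mathbb{R}_{\mathrm{an},\exp}$, which is o-minimal \cite{DM}. In an o-minimal structure, a discrete definable set is finite, and the finite members of a definable family have bounded cardinality \cite[Chapter 3]{D}.

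\begin{proof}[Proof of Lemma \ref{lemZ1}]
The $j$-th function is analytic on the interval and vanishes at $p=0$ to order exactly $j$. So a non-trivial combination is not identically zero, and its zero set is discrete. The functions are integrals of semialgebraic functions. Hence the zero sets form a definable family, with the $e_j$ and the coefficients as parameters, and their cardinalities are bounded.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lemZ2}]
Each $\xi_j$ is either $du/(iu)$ or
$$ \frac{(a_m-a_m')\,du}{(u-a_m)(u-a_m')} $$
with $m<n$. In both cases it is holomorphic and non-zero at $u=o$. Hence $T_j$ vanishes at $o$ to order exactly $j$. It follows that $T=\sum_je_jT_j$ is not identically zero on $R_o$ if the coefficients $e_j$ are not all zero.

The function $F=\sum_je_jC_j$ is holomorphic in the connected domain $\mathbb{C}\setminus R_o$. It is a Cauchy integral, so its jump across the open ray is $\pm2\pi iT$. Thus $F$ is not identically zero, and its zeros in $\T\setminus\{o\}$ form a discrete set.

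After we parametrize the ray, the real and imaginary parts of $C_j(a)$ become absolutely convergent multiple integrals. Their integrands are semialgebraic in the variables of integration and in $a$, $o$ and the $2n-1$ fixed points. So, for each $\mathbf{k}$, the zero sets form a definable family, and their cardinalities are bounded. There are only finitely many $\mathbf{k}$ of weight $k$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lemCyc}]
Consider the Hilbert space of functions on $(\mathbb{Z}/r\mathbb{Z})^\times$ with the uniform probability measure. For $x\in\mu_r$, let $v_x$ be the function $\sigma\mapsto\ell(x^\sigma)$. We first show that
\begin{equation}\label{eqK}
\Bigl\|\sum_xc_xv_x\Bigr\|^2\le K\sum_x|c_x|^2,\qquad K\ll_\varepsilon r^\varepsilon,
\end{equation}
for all complex numbers $c_x$.

Expand $\ell(x)=\sum_{-r/2<m\le r/2}\widehat\ell(m)x^m$. Since $\prod_{x\ne1}(1-x)=r$, we have $\widehat\ell(0)=(\log r)/r$. The total variation of $\ell$ around the cycle $\mu_r$ is $O(\log2r)$, so summation by parts gives $\widehat\ell(m)\ll(\log2r)/|m|$ for $m\ne0$. Put $G(t)=\sum_xc_xx^t$. Then
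$$ \sum_xc_xv_x(\sigma)=\sum_m\widehat\ell(m)G(m\sigma), $$
and Parseval's identity gives
$$ \sum_{\sigma\bmod r}|G(m\sigma)|^2\le\gcd(m,r)\,r\sum_x|c_x|^2 . $$
By the triangle inequality, (\ref{eqK}) holds with
$$ K^{1/2}=\Bigl(\frac r{\varphi(r)}\Bigr)^{1/2}\sum_m|\widehat\ell(m)|\gcd(m,r)^{1/2}\ll\Bigl(\frac r{\varphi(r)}\Bigr)^{1/2}(\log2r)^2\sum_{d\mid r}d^{-1/2}, $$
where $\varphi$ is Euler's function. This is $O_\varepsilon(r^{\varepsilon/2})$.

By duality, (\ref{eqK}) implies $\sum_x|\langle v_x,e\rangle|^2\le K$ for every unit vector $e$. Hence every orthogonal projection $\Pi$ satisfies
\begin{equation}\label{eqPi}
\sum_x\|\Pi v_x\|^2\le K\cdot\mathrm{rank}\,\Pi .
\end{equation}

The primitive $d$-th roots of unity become equidistributed in $\T$ as $d\to\infty$. So there are absolute constants $d_0$ and $\nu>0$ such that $\|v_x\|\ge2\nu$ whenever $x$ has order greater than $d_0$. Let $\mathcal{X}_r$ be the set of pairs $(x,y)$ such that $x$ has order at most $d_0$ or $\|v_x-v_y\|<\nu$. There are $O(r)$ pairs of the first kind. If $x$ has order greater than $d_0$ and $\|v_x-v_y\|<\nu$, then the projection of $v_y$ to the line $\mathbb{C}v_x$ has length at least $\nu$. By (\ref{eqPi}), this happens for at most $K/\nu^2$ elements $y$. Thus $\#\mathcal{X}_r\ll_\varepsilon r^{1+\varepsilon}$.

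Now let $(x_j,y_j)$ be as in the statement. By Theorem \ref{thmB}, the numbers $\ell(x_j)-\ell(y_j)$ span a space of dimension $\rho$ over $\mathbb{Q}$ as well. An integral linear relation among the $\ell(x)$ is a multiplicative relation among the numbers $(1-x)(1-x^{-1})$ with $x\ne1$. It is preserved by Galois conjugation, so it also holds for the $v_x$. Hence the vectors $v_{x_j}-v_{y_j}$ span a complex space of dimension at most $\rho$. If $\Pi$ is the projection to this space, then (\ref{eqPi}) gives
$$ t\nu^2\le\sum_j\|\Pi v_{x_j}-\Pi v_{y_j}\|^2\le4K\rho. \qedhere $$
\end{proof}

\begin{proof}[Proof of Lemma \ref{lemLat}]
Let $(A,C)$ be one of the pairs considered, and let $p=(p_1,p_2,p_3)$ be a corresponding triple of primes. The lattice $\Gamma=\{y\in\mathbb{Z}^3\mid p\cdot y=0\}$ has covolume $|p|\le2Y^{1+\tau}$. It contains the vector
$$ y=\Bigl(\frac A{p_1},\frac{C-A}{p_2},-\frac C{p_3}\Bigr),\qquad|y|\le3H/Y . $$
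Choose a reduced basis $u,w$ of $\Gamma$. Then $|u|\le|w|$, $|u||w|\le2|p|$ and $u\times w=\pm p$. Put $U=Y^{1/2-2\tau}$.

We first count the pairs for which $|u|<U$. The integer vectors orthogonal to a given primitive $u$ with $|u|<U$ form a plane lattice of covolume $|u|$. It has $O(Y^{2+2\tau}/|u|)$ points of length at most $2Y^{1+\tau}$. Summing over $u$, we find $O(Y^{2+2\tau}U^2)=O(Y^{3-2\tau})$ possible triples $p$. Each triple confines $(A,C)$ to a sublattice of $\mathbb{Z}^2$ of index $p_1p_2p_3\ge Y^3$. For large $H$, this leaves $O(H^2Y^{-2\tau})$ pairs, which are the exceptions.

Suppose now that $|u|\ge U$. Then $|w|\le2|p|/U\le M$. Write $y=m_1u+m_2w$ with $m_1,m_2\in\mathbb{Z}$. Taking vector products with $w$ and with $u$, we get
$$ |m_1|,|m_2|\le\frac{|y||w|}{|p|}\le\frac{2|y|}{|u|}\le V . $$
Since $u_1w_3-u_3w_1=\pm p_2\ne0$, the function
$$ \phi(t)=-\frac{p_1(u_1t+w_1)}{p_3(u_3t+w_3)}=1+\frac{p_2(u_2t+w_2)}{p_3(u_3t+w_3)} $$
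is a M\"obius transformation. It sends the points $-w_1/u_1$, $-w_2/u_2$, $-w_3/u_3$ of $\mathcal{F}_M$ to $0$, $1$, $\infty$, and it sends $m_1/m_2\in\mathcal{F}_V$ to $A/C$. So $A/C$ is the cross-ratio of these four points.
\end{proof}

\end{document}
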